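\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\IR}{{\mathbb R}}
\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\sA}{{\mathsf A}}
\newcommand{\sB}{{\mathsf B}}
\newcommand{\sC}{{\mathsf C}}
\newcommand{\sP}{{\mathsf P}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\p}{\partial}
\newcommand{\s}{\sigma}
\newcommand{\de}{\delta}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[Noetherianity of smooth definable germs]{Noetherianity of the smooth germs definable in a Denjoy-Carleman structure}
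\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A quasianalytic Denjoy-Carleman class $C_M$ is not, in general, stable under blowing down, and its local rings need not be Noetherian. We show that repairing the first defect also repairs the second. If $M$ has moderate growth, then the ring of $C^\infty$ germs definable in the o-minimal structure generated by $C_M$ is Noetherian in every dimension. Oka's coherence theorem and Artin's approximation theorem hold for these germs.
\end{abstract}

\maketitle

\section{Introduction}
Much of real-analytic geometry carries over to a quasianalytic Denjoy-Carleman class $C_M$. The class admits resolution of singularities \cite{BMselecta}, and the expansion $\IR_M$ of the real field by the restricted functions of class $C_M$ is o-minimal and polynomially bounded \cite{RSW}. Local algebra is more difficult. Weierstrass division fails \cite{Child}, and with it the classical proof that rings of germs are Noetherian. Belotto da Silva and Kiro \cite{BK} have recently found classes $C_M$ whose local rings are not Noetherian in any dimension $n\ge2$.

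There is a second difference from the analytic case. If $C_M$ is not the analytic class and $\s$ is the blowing-up of the origin in $\IR^2$, then there is a smooth function $F\notin C_M$ such that $F\circ\s\in C_M$, by Belotto da Silva, Bierstone and Kiro \cite[Thm.\,1.2]{BBK}. The germ of such a function is nevertheless definable in $\IR_M$. This leads us to the ring
\[
\cD_n:=\{\text{germs at $0\in\IR^n$ of $C^\infty$ functions definable in $\IR_M$}\}.
\]
Equivalently, a smooth germ belongs to $\cD_n$ if it becomes of class $C_M$ after composition with each of finitely many $C_M$ mappings from compact cubes, whose images cover a neighbourhood of $0$. The Taylor homomorphism $u\mapsto\hat u$ embeds $\cD_n$ in $\cF_n:=\IR[[x_1,\dots,x_n]]$, by \cite{Mil}.

We assume throughout that $M$ has \emph{moderate growth}; i.e.,
\begin{equation}\label{eq:mg}
M_{j+k}\le C^{j+k}M_jM_k,\quad\text{for some $C$ and all $j,k$}.
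\end{equation}

\begin{theorem}[Noetherianity and coherence]\label{thm:Main}
Let $C_M$ be a quasianalytic Denjoy-Carleman class of moderate growth. Then $\cD_n$ is Noetherian, for every $n$. It is an excellent Henselian regular local ring with completion $\cF_n$, and the sheaf of smooth definable germs on $\IR^n$ is coherent.
\end{theorem}

In particular, $\cD_n$ is a unique factorization domain, and a linear system over $\cD_n$ is solvable as soon as it is formally solvable. The same is true of nonlinear systems.

\begin{theorem}[Artin approximation]\label{thm:Artin}
Under the same hypothesis, let $G(x,y)\in\cD_{n+m}^{\,r}$. Suppose that $\bar y\in\cF_n^{\,m}$ satisfies $\bar y(0)=0$ and $\hat G(x,\bar y(x))=0$. Then, for every $c\geq1$, there exists $y\in\cD_n^{\,m}$ such that $G(x,y(x))=0$ and $\hat y\equiv\bar y \bmod (x)^c$.
\end{theorem}

Condition \eqref{eq:mg} is equivalent to the hypothesis $C_{M^2}=C_{M^{(2)}}$ of \cite[Thm.\,1.1]{BBK}. It holds for Denjoy's sequence $M_k=(\log(k+e))^k$, and also for the non-Noetherian class of \cite[Thm.\,1.1]{BK}. Thus a formally solvable system of $C_M$ equations may have no solution of class $C_M$, but it always has a smooth solution obtained from $C_M$ by blowing down, in the sense above. We do not treat sequences for which \eqref{eq:mg} fails.

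Both theorems follow by commutative algebra from a statement about linear systems. It says that a quantity which is determined by a definable system, up to a definable ambiguity, has a definable representative.

\begin{theorem}[Descent of formal solutions]\label{thm:Descent}
Under the same hypothesis, let $\sA,\sB,\sP$ be matrices and $g$ a vector with entries in $\cD_n$. Suppose that $\hat\sP(\ker\hat\sA)\subset\im\hat\sB$ over $\cF_n$, and that $\hat\sA h=\hat g$ for some vector $h$ over $\cF_n$. Then there is a vector $u$ over $\cD_n$ such that $\hat u-\hat\sP h\in\im\hat\sB$.
\end{theorem}

To prove Theorem \ref{thm:Descent}, we construct a sequence of approximate solutions $H_k$. Their errors decrease exponentially in $k$, and their $C_M$ norms in one fixed parametrization grow at most exponentially. They are patched together from formal solutions along strata, using approximate cut-off functions at scales $\de_k^m$, where $\de_k=M_k^{-1/k}$. Scales with $m>1$ become available after a power substitution, which is why we work in $\cD_n$. The patched functions are only piecewise smooth, and the main step (Proposition \ref{prop:smooth}) is to approximate them by smooth functions without losing the exponential bounds. An interpolation inequality then shows that $\sP H_k$ converges modulo $\im\sB$.

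Section \ref{sec:Prelim} contains the background and the estimates for definable functions that we need. In Section \ref{sec:Construction}, we construct the cut-off functions (\S\ref{ssec:Cutoff}), prove the smoothing and patching results (\S\S\ref{ssec:Smooth}, \ref{ssec:Patch}), and estimate formal division (\S\ref{ssec:Division}). Theorem \ref{thm:Descent} is proved in \S\ref{ssec:Descent}, and Theorems \ref{thm:Main} and \ref{thm:Artin} in Section \ref{sec:Proofs}.

\subsection{Earlier work on quasianalytic local rings}
The Noetherianity problem goes back to \cite{Child} and \cite[\S6]{BMselecta}. For the rings $\cD_n$, Nowak \cite{Ndiv} proved that formal divisibility implies divisibility. Bierstone and Milman \cite{BMmal} proved that a linear system with quasianalytic coefficients, which is formally solvable at every point, has a $C^\infty$ solution; that solution is not asserted to be quasianalytic. Equations in one unknown are solved with loss of regularity in \cite{BBB}. Besides its counterexamples, \cite{BK} proves that the two-dimensional local ring of $C_M$ is Noetherian under a growth condition which includes Denjoy's sequence. Theorem \ref{thm:Main} cannot be reached through Weierstrass preparation, which holds in a quasianalytic system only if all its germs are analytic \cite{PR}.

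The preprint \cite[Thm.\,7.1]{El} asserts that a system of smooth definable germs which properly contains the analytic germs is never Noetherian. Its argument requires that a formal series $f$ belong to $\cD_n$ whenever $f(x_1x_2,x_2,\dots,x_n)$ or $f(x_1^d,x_2,\dots,x_n)$ does. But it gives a definable function only on the image of $[0,\varepsilon]^n$ under these substitutions, and this image is not a neighbourhood of $0$. Theorem \ref{thm:Main} shows that the assertion is incorrect.

Several of our tools have precedents. Lemma \ref{lem:jets} is a variant of the estimate behind \cite[Lemma 3.4]{BBB}. Lemma \ref{lem:division} adds bounds to Hironaka's formal division with parameters, as used in \cite{BMrel,BMmal}. Induction over strata using \L ojasiewicz inequalities is classical \cite{Mal}. Polynomial approximations of cut-off functions are used in \cite{BK} to construct counterexamples.

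\section{Preliminaries}\label{sec:Prelim}
\subsection{Denjoy-Carleman classes}
Let $M=(M_k)$ be a logarithmically convex sequence with $M_0=1$. A smooth function $u$ is of class $C_M$ if it satisfies bounds $|\p^\beta u|\le C\rho^{|\beta|}\beta!M_{|\beta|}$ on each compact set. We assume \eqref{eq:mg} and quasianalyticity; i.e., $\sum M_k/((k+1)M_{k+1})=\infty$. Then $C_M$ is closed under differentiation, composition and reciprocals of nonvanishing functions \cite[\S4]{BMselecta}. We can assume that $M_1\ge2$. Thus $M_k\ge2^k$ and $M_jM_k\le M_{j+k}$, and for each $N$ there is $N'$ with $M_{Nk}\le M_k^{N'}$.

If $M_k^{1/k}$ is bounded, then $\cD_n$ is the ring of convergent power series (see \cite{vdDM}) and our theorems are classical. So we assume that
\[
\de=\de_k:=M_k^{-1/k}
\]
decreases to $0$. By \eqref{eq:mg}, $\de_j\le C\de_{2j}$. Hence there is $a>0$ such that
\begin{equation}\label{eq:delta}
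\de_j\le C(k/j)^a\de_k,\qquad 1\le j\le k.
\end{equation}
In particular, $\log(1/\de_k)=O(\log k)$.

A \emph{box} is a product of nondegenerate compact intervals, and $I=[0,1]$. For a smooth function $u$ on a box $T$, set
\[
\|u\|_\rho:=\sum_\beta\frac{\sup_T|\p^\beta u|}{\beta!\,\rho^{|\beta|}M_{|\beta|}}.
\]
This norm is complete and submultiplicative, and decreases as $\rho$ increases. We write $u\in C_M(T)$ if it is finite for some $\rho$. Given $\rho$ and a $C_M$ mapping $\varphi$ between boxes, the usual composition estimate gives $\rho',C$ such that $\|u\circ\varphi\|_{\rho'}\le C\|u\|_\rho$ for all $u$. By \eqref{eq:delta}, $\de_k^{-j}\le C^kM_j$ for all $j\geq 0$ and $k\geq1$. So Cauchy's estimates give
\begin{equation}\label{eq:Cauchy}
\|u\|_2\le C^k\sup\{|u(s)|:\dist(s,I)\le\de_k\},
\end{equation}
for every entire function $u$ of one complex variable, where the norm is taken on $I$.

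Let $\kappa(s):=(\sin^2(\pi s_i/2))_{i\le d}$. This mapping sends $\IR^d$ onto $I^d$, and $(0,1)^d$ onto itself. If $u\in C_M(I^d)$, then $u\circ\kappa$ is of class $C_M$ on $\IR^d$. Therefore $u$ is definable, and is determined by its Taylor series at any point of $I^d$.

\begin{lemma}[Interpolation and approximation]\label{lem:Fourier}
Given $\rho$ and an integer $l\ge1$, there are $\rho',C$ such that, for all $u\in C_M(I^d)$:
\begin{enumerate}
\item[(i)] $\|u\circ\kappa\|_{\rho'}\le C(\sup|u|)^{1-1/l}\|u\|_\rho^{1/l}$;
\item[(ii)] for every $j\ge1$, there is a polynomial $P$ of degree at most $Cj/\de_j$, with coefficients bounded by $C^{j/\de_j}\|u\|_\rho$, such that $\|(u-P)\circ\kappa\|_{\rho'}\le Ce^{-j}\|u\|_\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Fourier coefficients of $u\circ\kappa$ satisfy $|c_\xi|\le\sup|u|$ and
\[
(1+|\xi|)^i|c_\xi|\le C^{i+1}i!M_i\|u\|_\rho,\quad\text{for all } i.
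\]
Put $q=|\beta|+d+1$. The derivative $\p^\beta$ of any subseries of the Fourier series is bounded by $C^q\sup(1+|\xi|)^q|c_\xi|$, with the supremum taken over the terms of the subseries. For (i), write $|c_\xi|=|c_\xi|^{1-1/l}|c_\xi|^{1/l}$, take $i=lq$, and use $((lq)!M_{lq})^{1/l}\le C^qq!M_q$.

For (ii), the partial sum over $\max|\xi_i|\le D$ equals $P\circ\kappa$, where $P$ is a combination of products of Chebyshev polynomials. The degree of $P$ is at most $dD$, and its coefficients are at most $C^D\sup|u|$. For the remaining $\xi$, take $i=q+j$ to get
\[
(1+|\xi|)^q|c_\xi|\le C^qq!M_q\,\bigl(Cj/(D\de_j)\bigr)^j\|u\|_\rho.
\]
Now choose $D=\lceil eCj/\de_j\rceil$.
\end{proof}

\subsection{Definable sets and tame sequences}
``Definable'' means definable with parameters in $\IR_M$. We use definable choice and the basic properties of dimension \cite{vdD}. Polynomial boundedness means that a positive definable function of $t>0$ exceeds some power $t^m$ for all small $t$. We also use the following three theorems.
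\begin{enumerate}
\item[(D1)] \emph{Parametrization} \cite[\S\S4, 5]{RSW}; see also \cite{RS}. Every bounded definable set $S\subset\IR^n$ is a finite union of sets $\tau((0,1)^d)$, where $\tau\in C_M(I^d)^n$ and $0\le d\le\dim S$.
\item[(D2)] \emph{Description by terms} \cite[Thm.\,5.5]{Nelim}; see also \cite[Thm.\,B]{RS}. Every definable function is given piecewise by finitely many terms. Terms are built from constants and variables using sums, products, reciprocals, roots, and functions of class $C_M$ on cubes $[-1,1]^r$; each operation is extended by $0$ where it is undefined.
\item[(D3)] \emph{Resolution of singularities} \cite[\S5]{BMselecta}. If $f\not\equiv0$ is of class $C_M$ on $\IR^n$, then there are finitely many $\varphi\in C_M(I^n)^n$, whose images cover $I^n$, such that each $(f\circ\varphi)\det\varphi'$ is a monomial times a nowhere vanishing $C_M$ function.
\end{enumerate}

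We call a family $\cP=\{\tau\}$ as in (D1) a \emph{parametrization} of $S$. For a function $u$ on $S$, put $\|u\|_{\cP,\rho}:=\max_\tau\|u\circ\tau\|_\rho$. This is understood to be infinite unless each $u\circ\tau$ extends smoothly to $I^d$. A bounded definable function has finite norm for some $(\cP,\rho)$, by (D1) applied to its graph.

Let $f:S\to S'$ be a definable mapping between bounded sets. Given $(\cP',\rho')$ for $S'$, there is $(\cP,\rho)$ for $S$ such that
\begin{equation}\label{eq:pullback}
\|u\circ f\|_{\cP,\rho}\le C\|u\|_{\cP',\rho'},\quad\text{for all } u.
\end{equation}
Indeed, for each $\tau'\in\cP'$, choose a definable solution $s(x)$ of $\tau'(s)=f(x)$ in the open cube, where one exists, and apply (D1) to its graph. The same argument treats finitely many $f$ at once. In particular, any two norms $\|\cdot\|_{\cP,\rho}$ on $S$ are dominated by a third.

We will work with sequences of functions $u=(u_k)$, possibly vector-valued. \emph{The index $k$ is usually omitted, all assertions are for large $k$, and constants do not depend on $k$.}

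\begin{definition}[Sequences of functions]
A sequence $u$ on a bounded definable set is
\begin{itemize}
\item \emph{tame} if $\|u\|_{\cP,\rho}\le C^k$, for some $\cP,\rho,C$;
\item \emph{small} if $\|u\|_{\cP,\rho}\le e^{-ck}$, for some $\cP,\rho$ and $c>0$.
\end{itemize}
It is \emph{negligible} on a set (which may depend on $k$) if $(\sup|u|)^{1/k}\to0$ there. A sequence on a box is \emph{admissible} if $\log\|u\|_\rho\le k\de^{-N}$, for some $\rho,N$. It is \emph{regular} if it is both tame and admissible.
\end{definition}

These classes are closed under sums and products. Tameness is also preserved by definable pull-back and by piecewise definition on a finite definable partition. So the terms of a tame sequence may be discontinuous, whereas those of a regular sequence are smooth. Lemma \ref{lem:Fourier} has two consequences.
\begin{enumerate}
\item[(T1)] A tame sequence with $\sup|u|\le e^{-ck}$, $c>0$, is small.
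\item[(T2)] An admissible sequence differs by a tame negligible sequence from a sequence of polynomials of degree at most $L$, with coefficients at most $e^L$, where $L=k\de^{-N'}$ for some $N'$.
\end{enumerate}
For (T1), apply (i) to each $u\circ\tau$, with $l$ large. For (T2), apply (ii) with $j=\lceil2k\de^{-N-1}\rceil$, and use \eqref{eq:delta}. Polynomials as in (T2) are admissible on every box.

\subsection{Derivatives of a smooth definable function}
Let $X\subset\IR^n$ be a box, with a norm $\|\cdot\|_{\cP,\rho}$. We say that a $C_M$ mapping $\s:I^d\to X$ is \emph{adapted} to this norm if there are $\rho',N$ such that
\begin{equation}\label{eq:adapted}
\|(\p^\gamma u)\circ\s\|_{\rho'}\le\gamma!\,M_{|\gamma|+1}^N\|u\|_{\cP,\rho},\quad\text{for all $\gamma$ and all $u\in C^\infty(X)$}.
\end{equation}
If $\s$ is adapted, then so is $\s\circ\varphi$, for any $C_M$ mapping $\varphi$ between cubes.

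\begin{lemma}[{\it A priori} estimate for derivatives]\label{lem:jets}
$X$ is the union of the images of finitely many adapted mappings.
\end{lemma}

\begin{proof}
Consider those $\tau\in\cP$ with $d=n$ and $\det\tau'\not\equiv0$. Their compact images cover a dense subset of $X$, and therefore all of $X$. Apply (D3) to each $\det(\tau\circ\kappa)'$. We get mappings $\s=\tau\circ\kappa\circ\varphi$, whose images cover $X$, with $\det\s'$ equal to a monomial $s^\alpha$ times a unit. By Cramer's rule,
\[
s^\alpha\,(\p_iu)\circ\s=\sum_la_{il}\,\p_l(u\circ\s),\qquad a_{il}\in C_M(I^n).
\]
Choose $\rho_1$ such that $\|a_{il}\|_{\rho_1}<\infty$ and $\|u\circ\s\|_{\rho_1}\le C\|u\|_{\cP,\rho}$.

Write $[f]_j:=\max_{|\beta|=j}\sup|\p^\beta f|/\beta!$. Then $[\p_lf]_j\le(j+1)[f]_{j+1}$. Also $[f]_j\le[s_lf]_{j+1}$, since $f$ is the average of $\p_l(s_lf)$ over the segment to $\{s_l=0\}$. By Leibniz's rule, multiplication by $a_{il}$ preserves a bound $[f]_j\le c_j\rho_1^jM_{j+i}$, with $c_j$ nondecreasing, up to the factor $\|a_{il}\|_{\rho_1}$. Put $p=|\alpha|+1$. Induction on $q=|\gamma|$ now gives
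\[
[(\p^\gamma u)\circ\s]_j\le C^{q+1}\rho_1^j\,(j+pq)^qM_{j+pq}\,\|u\|_{\cP,\rho}.
\]
Since $(j+pq)^q\le e^{j+pq}n^q\gamma!$ and $M_{j+pq}\le C^{j+q}M_jM_q^p$, we obtain \eqref{eq:adapted}.
\end{proof}

In particular,
\begin{equation}\label{eq:sup}
\sup_X|\p^\gamma u|\le\gamma!\,M_{|\gamma|+1}^N\|u\|_{\cP,\rho}.
\end{equation}
So the smooth functions of finite norm form a Banach space, which is continuously embedded in $C^\infty(X)$. All its elements are definable.

\section{Construction of approximate solutions}\label{sec:Construction}
\subsection{Cut-off functions and {\it a priori} estimates}\label{ssec:Cutoff}
Consider the polynomial
\[
\Pi(\theta):=\sum_{j=k}^{2k-1}\binom{2k-1}{j}\theta^j(1-\theta)^{2k-1-j}.
\]
It satisfies $\Pi(1-\theta)=1-\Pi(\theta)$, and $|\Pi(\theta)|\le C^k|\theta|^k$ for complex $|\theta|\le2$. Moreover,
\begin{equation}\label{eq:Pi}
0\le\Pi(\theta)\le(4\theta)^j,\qquad0\le\theta\le1,\quad0\le j\le k.
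\end{equation}
Let $\eta=\de^m$, with $m\ge1$ fixed, and let $\nu=\nu_k$ be positive integers bounded by a fixed power of $1/\de$. We define the \emph{cut-off function}
\[
\chi(b)=\chi_{\eta,\nu}(b):=\Pi\bigl((1-e^{-z})^\nu\bigr),\quad\text{where } z=(b/\eta)^2.
\]
It is even and entire, and maps $\IR$ into $[0,1]$. By \eqref{eq:Pi}, $\chi$ is negligible on $\{|b|\le\eta\de\}$, and $1-\chi$ is negligible on $\{|b|\ge\eta/\de\}$. We write $b_+^\alpha$ for the function equal to $b^\alpha$ if $b>0$, and to $0$ if $b\le0$.

\begin{lemma}[Estimates for the cut-off function]\label{lem:cutoff}
Let $J=[-R,R]$.
\begin{enumerate}
\item[(i)] For any integers $0\le j=j_k\le k$, the sequence $z^{-j}\chi$ is regular on $J$. The sequence $\chi(|w|)$ is regular on every box in $\IR^n$.
\item[(ii)] Fix positive integers $N,q_0$. Let $L=k\de^{-N}$ and $\nu=\lceil\de^{-N-2}\rceil$. There are functions $\psi_\alpha$, for $\alpha\in q_0^{-1}\IZ$ and $|\alpha|\le L$, which are admissible on $J$ uniformly in $\alpha$, such that
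\[
\|\psi_\alpha-b_+^\alpha\chi\|_{\cP,2}\le e^{-L/(10\de)}
\]
for a fixed parametrization $\cP$ of $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parametrize $J$ by $b=\pm Rs^q$ and the points $0,\pm R$, where $q\ge2m+2$ (and $q_0$ divides $q$, in case (ii)). Let $s$ be complex, with $\dist(s,I)\le\de$. If $|s|\le\de^{1/2}$, then $|z|\le\de$. Otherwise, $|\arg z|\le\de^{1/3}$. In both cases,
\begin{equation}\label{eq:theta}
|1-e^{-z}|\le2|z|\quad\text{and}\quad|1-e^{-z}|^\nu\le2.
\end{equation}
To see the second inequality in the sector, note that $|1-e^{-z}|\le1$ if $|\operatorname{Im}z|\le1$, while $\operatorname{Re}z\ge\de^{-1/3}/2$ if $|\operatorname{Im}z|>1$.

It follows that $|z^{-j}\chi|\le C^k$ for these $s$. So $z^{-j}\chi$ is tame, by \eqref{eq:Cauchy}, and $\chi(|w|)$ is tame by pull-back. Both extend to entire functions of size at most $\exp(Ck\nu\eta^{-2})$ on any fixed complex ball, so they are admissible. This proves (i).

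For (ii), put $K=L/\de$. For $0<\gamma\le1$, let
\[
G_\gamma(Z):=\frac1{\Gamma(\gamma)}\int_0^Zt^{\gamma-1}e^{-t}\,dt.
\]
This is $Z^\gamma$ times an entire function bounded by $2e^{|Z|}$. Choose $\gamma,\gamma'\in(0,1]$ so that $\alpha+2\gamma$ is an even integer and $\alpha+2\gamma'$ is an odd integer. Set
\[
\psi_\alpha(b):=\tfrac12\chi(b)\,|b|^\alpha\bigl(G_\gamma(Kz)+\sgn(b)\,G_{\gamma'}(Kz)\bigr).
\]
Since $\chi$ vanishes to order $2\nu k>L$ at $0$, the function $\psi_\alpha$ extends to an entire function vanishing at $0$. Estimating it on the circle of radius $R+1$ shows that it is admissible.

In the variable $s$, the difference $\psi_\alpha-b_+^\alpha\chi$ is the entire function
\[
\tfrac12\chi\cdot R^\alpha s^{q\alpha}\bigl((G_\gamma(Kz)-1)\pm(G_{\gamma'}(Kz)-1)\bigr).
\]
Let $\dist(s,I)\le\de$. If $|z|\ge1/4$, then $z$ lies in the sector, and
\[
|\chi\cdot R^\alpha s^{q\alpha}|\le C^k(2/\eta)^L,\qquad|G_\gamma(Kz)-1|\le e^{-K/8}.
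\]
If $|z|\le1/4$, then $|\chi|\le C^k|2z|^{\nu k}$ by \eqref{eq:theta}, so that
\[
|\chi\cdot R^\alpha s^{q\alpha}|\le C^k(2/\eta)^L2^{-\nu k},\qquad|G_\gamma(Kz)-1|\le e^K.
\]
The same holds for $\gamma'$. Since $k+L\log(2/\eta)=o(K)$ and $\nu k\ge K/\de$, the assertion follows from \eqref{eq:Cauchy}.
\end{proof}

\subsection{A smoothing construction}\label{ssec:Smooth}
Fix a box $X\subset\IR^n$.

\begin{definition}[Chains]
A \emph{chain} on $X$ is a sequence of bounded mappings $t^j:\Omega_j\to\IR^{n+j}$, $0\le j\le r$, with $\Omega_0=X$, $t^0(x)=x$ and $t^{j+1}=(t^j,u)$, where each step is of one of two types:
\begin{enumerate}
\item[(a)] $\Omega_{j+1}=\Omega_j$ and $u=G\circ t^j$, with $G$ of class $C_M$ on a box containing $t^j(\Omega_j)$;
\item[(b)] $\Omega_{j+1}=\Omega_j\cap\{b>0\}$ and $u=ab^\alpha$, with $a,b$ components of $t^j$ and $\alpha$ rational.
\end{enumerate}
We write $\Omega=\Omega_r$ and $t=t^r$. Let $\Omega(\varepsilon)$ denote the subset of $\Omega$ where all the functions $b$ from steps of type (b) are at least $\varepsilon$.
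\end{definition}

The set $\Omega$ is definable and open in $X$, and $t$ is continuous.

\begin{lemma}[Description by chains]\label{lem:chains}
Let $f:Y\to I^d$ be definable, where $Y\subset X$. There are finitely many chains of the form $t=(x,\dots,\lambda)$, with $\lambda:\Omega\to I^d$, such that every $x\in Y$ satisfies $x\in\Omega$ and $f(x)=\lambda(x)$ for at least one of them.
\end{lemma}

\begin{proof}
We can concatenate chains, append a polynomial in the components, and impose that a component be positive. We claim that, for every term $F$, there are finitely many chains, each with components $a$ and $b>0$, such that at every $x\in X$ one of them is defined and gives $F(x)=a(x)/b(x)$.

We argue by induction on $F$. Sums and products are clear. The reciprocal of $F(x)$ is either $0$, or $ab/a^2$ with $a^2>0$. A root is either $0$, or $\pm(\pm a)^{1/q}/b^{1/q}$ with $\pm a>0$. Next, suppose that $F(x)$ lies in a given interval $[c_0,c_1]$. Either it is an endpoint, which we append as a constant, or $c_0b<a<c_1b$ at $x$. In the latter case we impose these inequalities and append $a/b$. Either way, $F(x)$ is the value at $x$ of a component which takes all its values in $[c_0,c_1]$. This allows us to apply a restricted $C_M$ function by a step of type (a), and proves the claim.

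The lemma follows from (D2), using the last argument with $[c_0,c_1]=I$.
\end{proof}

\begin{proposition}[Smoothing]\label{prop:smooth}
Consider a chain, a box $T\supset t(\Omega)$, and $m\ge1$. Let $U$ be a vector-valued sequence which is admissible on $T$ and tame on $t(\Omega)$. Then there are a regular sequence $P$ on $X$, and a sequence $\omega:X\to[0,1]$ vanishing outside $\Omega$, such that $P-\omega\cdot(U\circ t)$ is negligible on $X$ and $1-\omega$ is negligible on $\Omega(\de^m)$.
\end{proposition}

\begin{proof}
We use induction on $r$. If $r=0$, take $P=U$ and $\omega=1$. Let $r>0$. By (T2), we can assume that $U$ consists of polynomials, with the bounds stated there. Put $S=t^{r-1}(\Omega_{r-1})$, and let $y$ denote the variable in $\IR^{n+r-1}$.

If the last step is of type (a), then $U(y,G(y))$ is admissible on the domain of $G$. It is tame on $S$, by pull-back. So the inductive hypothesis applies.

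If the last step is of type (b), write
\[
U(y,ab^\alpha)=\sum_iP_i(y)\,b^{i\alpha},
\]
where the $P_i$ are polynomials and $a,b$ are coordinates of $y$. Fix a box $T'\supset S$. Choose $N$ so that $L=k\de^{-N}$ bounds the number of terms, the numbers $|i\alpha|$, and $\log\|P_i\|_1$ on $T'$. Apply Lemma \ref{lem:cutoff}(ii) with $\eta=\de^{m+1}$, and set
\[
U'(y):=\sum_iP_i(y)\,\psi_{i\alpha}(b).
\]
This sequence is admissible on $T'$. On $S$, we have
\[
U'=\mathbf 1_{\{b>0\}}\,\chi(b)\,U(y,ab^\alpha)+\sum_iP_i\cdot(\psi_{i\alpha}-b_+^{i\alpha}\chi).
\]
The first summand is tame, because $y\mapsto(y,ab^\alpha)$ is a definable mapping from $S\cap\{b>0\}$ to $t(\Omega)$. By \eqref{eq:pullback}, the second has norm at most $CLe^Le^{-L/(10\de)}$ in a fixed parametrization of $S$. It is therefore tame and negligible. So $U'$ is tame on $S$, and the inductive hypothesis gives $P$ and $\omega'$ for $U'$. Take $\omega=\omega'\cdot\mathbf 1_{\{b>0\}}\chi(b)$.
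\end{proof}

\subsection{Patching}\label{ssec:Patch}
The next result takes the place of a partition of unity.

\begin{proposition}[Patching approximate solutions]\label{prop:patch}
Let $\sC$ be a matrix of bounded functions on $X$, and let $f$ be a tame sequence on $X$. Suppose that $X=\bigcup\s(\{\Delta\ne0\})$, for finitely many pairs $\s\in C_M(I^d)^n$, $\Delta\in C_M(I^d)$. Assume that, for each pair and each $m\geq1$, there are constants $m',c>0$ and regular sequences $\zeta,U$ on $X\times I^d$ such that:
\begin{enumerate}
\item[(i)] $0\le\zeta\le1$ and $|\zeta(x,\lambda)f(x)-\sC(x)U(x,\lambda)|\le e^{-ck}$ everywhere;
\item[(ii)] $1-\zeta$ is negligible on $\{|\Delta(\lambda)|\ge\de^m,\ |x-\s(\lambda)|\le\de^{m'}\}$.
\end{enumerate}
Then there are a regular sequence $H$ on $X$ and $c'>0$ such that $|f-\sC H|\le e^{-c'k}$.
\end{proposition}

\begin{proof}
Choose a definable section of each $\s|_{\{\Delta\ne0\}}$ over its image, and apply Lemma \ref{lem:chains}. Then $X$ is a finite union of sets
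\[
Y_i=\{x\in\Omega:\ \s(\lambda(x))=x,\ \Delta(\lambda(x))\ne0\},
\]
where the pair and the chain depend on $i$. Given $i$ and $m$, apply Proposition \ref{prop:smooth} to the vector $(\zeta,U)$. We get regular sequences $Z,P$ on $X$ such that
\[
|Z|\le2,\qquad|Zf-\sC P|\le2e^{-ck},
\]
and $1-Z$ is negligible on
\[
V_{i,m}(\de):=\{x\in\Omega(\de^m):\ |\Delta(\lambda(x))|\ge\de^m,\ |x-\s(\lambda(x))|\le\de^{m'}\}.
\]

Regard $\de>0$ for the moment as a real parameter. We claim that, for every compact definable $Y\subset X$, there are $p$ and finitely many $(i,m)$ such that the sets $V_{i,m}(\de)$ cover the $\de^p$-neighbourhood of $Y$ in $X$, for all small $\de$.

We use induction on $\dim Y$, starting with $Y=\emptyset$. Let $Y'$ be the closure of the union of the frontiers $\overline{Y\cap Y_i}\setminus(Y\cap Y_i)$. Since $\dim Y'<\dim Y$, the claim holds for $Y'$, with some exponent $p'$. The sets
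\[
K_i(\de):=\{y\in Y\cap Y_i:\ \dist(y,Y')\ge\de^{p'}/2\}
\]
are compact. The functions $b$ of the chain and $|\Delta\circ\lambda|$ are continuous and positive on $K_i(\de)$. By polynomial boundedness, they are greater than $\de^m$ there, for some $m$. Then $V_{i,m}(\de)$ is a neighbourhood of $K_i(\de)$ in $X$. By polynomial boundedness again, it contains the $\de^p$-neighbourhood of $K_i(\de)$, for some $p>p'$. A point within $\de^p$ of $Y$ is within $\de^p$ of some $K_i(\de)$, or within $\de^{p'}$ of $Y'$. The claim follows.

Take $Y=X$, and number the corresponding sequences $(Z_j,P_j)$, $1\le j\le r$. Then $\prod_j(1-Z_j)$ is negligible on $X$. Put $H:=\sum_jP_j\prod_{i<j}(1-Z_i)$. We conclude from the identity
\[
f-\sC H=\sum_j(Z_jf-\sC P_j)\prod_{i<j}(1-Z_i)+f\prod_j(1-Z_j).\qedhere
\]
\end{proof}

\subsection{Formal division and {\it a priori} estimates}\label{ssec:Division}
Let $\cR=C_M(I^d)$; this ring is an integral domain. Let $0\ne\Delta\in\cR$ and $w=(w_1,\dots,w_n)$. We consider operators on vector-valued series $u=\sum u_\gamma w^\gamma$, of the form $(Du)_\beta=\sum_\gamma D_{\beta\gamma}u_\gamma$, where the $D_{\beta\gamma}$ are matrices over $\cR[1/\Delta]$. We call $D$ \emph{controlled} if there are $N,N',\rho$ such that, whenever $|\beta|<\ell$,
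\begin{equation}\label{eq:controlled}
D_{\beta\gamma}=0\ \text{ for }|\gamma|\ge N\ell,\qquad\|\Delta^{N\ell}D_{\beta\gamma}\|_\rho\le M_\ell^{N'}.
\end{equation}
(In particular, $\Delta^{N\ell}D_{\beta\gamma}$ has entries in $\cR$.) By \eqref{eq:mg}, controlled operators are closed under sums and composition. They remain controlled if $\Delta$ is replaced by a nonzero multiple. They act on series over any field containing $\cR$, and can be evaluated at any $\lambda\in I^d$ with $\Delta(\lambda)\ne0$. Identities between them are preserved in both cases.

\begin{lemma}[Division with bounds]\label{lem:division}
Let $A=\sum A_\gamma w^\gamma$ be a matrix over $\cR[[w]]$ with $\|A_\gamma\|_\rho\le M_{|\gamma|+1}^N$. Then multiplication by $A$ is controlled, and there are $\Delta\ne0$ and a controlled operator $D$ such that $ADA=A$.
\end{lemma}

\begin{proof}
The first assertion is clear. Let $\mathbb K$ be the field of fractions of $\cR$, and let $\mathcal M$ be the image of $A$ over $\mathbb K[[w]]$. Order the monomials $w^\beta\mathbf e_i$ lexicographically by $(|\beta|,\beta,i)$. By Dickson's lemma, the least monomials of the nonzero elements of $\mathcal M$ are the multiples of finitely many of them, $\mu_1,\dots,\mu_r$. Choose $Q_j$ such that $AQ_j$ has least monomial $\mu_j$. After truncating $Q_j$ and multiplying it by an element of $\cR$, we can assume that its entries lie in $\cR[w]$ and that
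\[
AQ_j=\Delta\cdot(\mu_j-R_j),
\]
with the same $\Delta$ for all $j$, and with every monomial of $R_j$ greater than $\mu_j$.

Give $w^\beta\mathbf e_i$ the weight $K^{n+1}|\beta|+\sum_lK^{n+1-l}\beta_l+i$, where $K$ is a fixed large integer. Then every monomial of $R_j$ has greater weight than $\mu_j$. Assign each monomial to the first $\mu_j$ which divides it, if there is one. This gives a decomposition $u=\sum q_j(u)\mu_j+q_0(u)$, in which no monomial of $q_0(u)$ is divisible by any $\mu_j$. The operator $\Theta u:=\sum q_j(u)R_j$ raises weights, so $\tilde u:=\sum_{i\ge0}\Theta^iu$ is well-defined. Setting $Du:=\Delta^{-1}\sum q_j(\tilde u)Q_j$, we get
\[
u=\tilde u-\Theta\tilde u=ADu+q_0(\tilde u).
\]
If $u\in\mathcal M$, then $q_0(\tilde u)\in\mathcal M$, so that $q_0(\tilde u)=0$. Hence $ADA=A$.

It remains to show that $\sum\Theta^i$ is controlled. An entry of $\Theta^i$ is a sum over paths of $i$ steps. Each step replaces a factor $\mu_j$ by a monomial of $R_j$, and contributes the coefficient of that monomial. Consider a path which ends in degree less than $\ell$. Since weights increase, its length $i$ and its initial degree are $O(\ell)$. The degrees $d_1,\dots,d_i$ of the monomials used therefore satisfy $\sum(d_s+1)\le N_1\ell$, for a constant $N_1$. There are at most $C^\ell$ such paths. After multiplication by $\Delta^i$, the contribution of each lies in $\cR$ and has norm at most $\prod M_{d_s+1}^{N_2}\le M_{N_1\ell}^{N_2}$. This gives \eqref{eq:controlled}.
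\end{proof}

From now on, let $\sA,\sB,\sP,g$ be as in Theorem \ref{thm:Descent}. Choose smooth definable representatives on a box $X_0$ centred at $0$, and a norm $\|\cdot\|_{\cP,\rho}$ which is finite on their entries. For a smooth function $u$ and a mapping $\s$ into its domain, write
\[
u^\s:=\sum_\gamma\frac{(\p^\gamma u)\circ\s}{\gamma!}\,w^\gamma.
\]

\begin{lemma}[Formal solutions along strata]\label{lem:strata}
There are finitely many adapted mappings $\s:I^d\to X_0$, each with a function $\Delta$ and controlled operators $D,E$ satisfying
\begin{equation}\label{eq:homotopy}
g^\s=\sA^\s Dg^\s,\qquad\sP^\s=\sB^\s E+\sP^\s D\sA^\s,
\end{equation}
such that the sets $\s(\{\Delta\ne0\})$ cover a neighbourhood of $0$.
\end{lemma}

\begin{proof}
First let $\s$ be any adapted mapping such that $\s(\lambda_0)=0$ for some $\lambda_0\in I^d$. Let $D$ and $D'$ be given by Lemma \ref{lem:division} for $\sA^\s$ and $\sB^\s$, with a common $\Delta$. Put $E:=D'\sP^\s(1-D\sA^\s)$.

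Taylor expansion at $\lambda_0$ embeds $\cR$ in the field of fractions $\mathbb L$ of $\IR[[\lambda-\lambda_0]]$. The substitution $x\mapsto\hat\s(\lambda)+w$ defines homomorphisms
\[
\cF_n\longrightarrow\IR[[\lambda-\lambda_0,w]]\longrightarrow\mathbb L[[w]],
\]
whose composite sends $\hat u$ to $u^\s$, for each entry $u$ of our data. Both are flat: the first adjoins variables, up to a change of coordinates, and the second is localization and completion at $(w)$. Therefore, over $\mathbb L[[w]]$, we have $g^\s\in\im\sA^\s$ and $\sP^\s(\ker\sA^\s)\subset\im\sB^\s$. The operator $1-D\sA^\s$ takes values in $\ker\sA^\s$, so \eqref{eq:homotopy} follows.

We now show, by induction on $\dim Y$, that the germ at $0$ of any definable $Y\subset X_0$ is covered by finitely many of these sets $\s(\{\Delta\ne0\})$. By Lemma \ref{lem:jets}, definable choice and (D1), $Y$ is covered by the images of finitely many adapted mappings $\s$ with $d\le\dim Y$. We can discard those whose compact image does not contain $0$. For the others, $\dim\s(\{\Delta=0\})<d$ by quasianalyticity, and the inductive hypothesis applies to these sets.
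\end{proof}

\subsection{Proof of Theorem \ref{thm:Descent}}\label{ssec:Descent}
Fix a box $X$ centred at $0$, inside the neighbourhood given by Lemma \ref{lem:strata}.

\begin{proposition}[Approximate solutions]\label{prop:approx}
\leavevmode
\begin{enumerate}
\item[(i)] There is a regular sequence $H$ on $X$ such that $g-\sA H$ is small.
\item[(ii)] Let $v$ be a tame sequence of smooth functions on $X$ such that $\sA v$ is small. Then there is a regular sequence $\Lambda$ such that $\sP v-\sB\Lambda$ is small.
\end{enumerate}
\end{proposition}

\begin{proof}
In case (i), put $\sC=\sA$, $f=v=g$ and $r=0$. In case (ii), put $\sC=\sB$, $f=\sP v$ and $r=\sA v$. In both cases, \eqref{eq:homotopy} gives controlled operators $E_1,E_2$ such that
\begin{equation}\label{eq:local}
f^\s=\sC^\s E_1v^\s+E_2r^\s
\end{equation}
at every $\lambda$ with $\Delta(\lambda)\ne0$ and $\s(\lambda)\in X$.

Choose a norm $\|\cdot\|_{\cP,\rho}$ on $X$ which is finite on $\sC$, at most $C_0^k$ on $f$ and $v$, and at most $e^{-ck}$ on $r$, where $C_0\geq1$. Cover $X$ by the images of mappings $\s'$ adapted to this norm. Parametrize the compact sets $\{(\lambda,\lambda'):\s(\lambda)=\s'(\lambda')\}$, pull back $\s,\Delta,E_1,E_2$, and discard the cubes on which $\Delta\equiv0$. We can thus assume that each $\s$ maps into $X$ and is adapted to the new norm, and that $X=\bigcup\s(\{\Delta\ne0\})$. Since $f-\sC H$ is tame for any regular $H$, it is enough, by (T1), to verify the hypotheses of Proposition \ref{prop:patch}.

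\medskip\noindent
\emph{Step I. Truncation.} Fix $\s$, and an integer $N$ for which $E_1$ and $E_2$ satisfy \eqref{eq:controlled}. For $1\le\ell\le k$, let $\Phi$ and $\Psi$ be the parts of degree less than $\ell$ of $\Delta^{2N\ell}E_1v^\s$ and $\Delta^{2N\ell}E_2r^\s$, respectively. By \eqref{eq:adapted} and \eqref{eq:controlled}, the sums of the norms of their coefficients are at most $C_0^kM_\ell^{N_1}$ and $e^{-ck}M_\ell^{N_1}$, for a fixed norm on $\cR$ and a constant $N_1$.

Substitute $w=x-\s(\lambda)$. If $\Delta(\lambda)\ne0$, then $\Delta^{2N\ell}f-\sC\Phi-\Psi$ vanishes to order $\ell$ at $x=\s(\lambda)$, by \eqref{eq:local}. We bound its derivatives of order $\ell$ in $x$ using \eqref{eq:sup}, and apply Taylor's formula. Since $M_\ell\le\de^{-\ell}$, we get
\begin{equation}\label{eq:Taylor}
|\Delta^{2N\ell}f-\sC\Phi|\le\de^{-N_2\ell}\bigl(C_0^k|w|^\ell+e^{-ck}\bigr),
\end{equation}
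where $N_2$ is independent of $k$ and $\ell$.

\medskip\noindent
\emph{Step II. Cutting off.} Given $m$, choose $\varepsilon>0$, and then an integer $m'>2$, such that
\[
\varepsilon\bigl(N_2+2N(m+2)\bigr)\le c/2,\qquad(m'-2)\,\varepsilon/2\ge c+\log C_0.
\]
Put $\ell=\lfloor\varepsilon k/\log(1/\de)\rfloor$. Then $\ell\to\infty$, $\ell=o(k)$ and $e^{-\varepsilon k}\le\de^\ell\le e^{-\varepsilon k/2}$. With $\eta=\de^{m+1}$ and $\eta'=\de^{m'-1}$, define
\[
\zeta:=\chi_{\eta,1}(\Delta)\,\bigl(1-\chi_{\eta',1}(|w|)\bigr),\qquad U:=\zeta\,\Delta^{-2N\ell}\Phi.
\]
Both $\eta^{-2N\ell}$ and a fixed $C_M$ norm of $\Phi$ on $X\times I^d$ are at most $C^k$. So $\zeta$ and $U$ are regular, by Lemma \ref{lem:cutoff}(i). They vanish where $\Delta=0$, and condition (ii) of Proposition \ref{prop:patch} holds. Finally, by \eqref{eq:Pi},
\begin{gather*}
\chi_{\eta,1}(\Delta)\,\Delta^{-2N\ell}\le(2/\eta)^{2N\ell}\le\de^{-2N(m+2)\ell},\\
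\bigl(1-\chi_{\eta',1}(|w|)\bigr)|w|^\ell\le\bigl(4|w|e^{-(|w|/\eta')^2}\bigr)^\ell\le(2\eta')^\ell\le C_0^{-k}e^{-ck}.
\end{gather*}
Together with \eqref{eq:Taylor}, these give $|\zeta f-\sC U|\le2e^{-ck/2}$. So condition (i) holds as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Descent}]
Take $H$ from Proposition \ref{prop:approx}(i). The sequence $v_k:=H_{k+1}-H_k$ satisfies the hypothesis of (ii). So there is a regular sequence $\Lambda$ such that $\sP v-\sB\Lambda$ is small. For $k_0$ large, the series
\[
u:=\sP H_{k_0}+\sum_{k\ge k_0}(\sP v_k-\sB\Lambda_k)
\]
converges in one of the Banach spaces described after \eqref{eq:sup}. Thus $u$ is smooth and definable on $X$. Moreover,
\[
\Bigl(\sP H_k-\sB\sum_{k_0\le j<k}\Lambda_j,\ \sA H_k\Bigr)\longrightarrow(u,g)\quad\text{in } C^\infty(X).
\]
A submodule of a finite free $\cF_n$-module is closed under coefficientwise limits, by Krull's intersection theorem and because its truncations are finite-dimensional. Hence $(\hat u,\hat g)=(\hat\sP a-\hat\sB b,\,\hat\sA a)$, for some formal vectors $a,b$. Since $a-h\in\ker\hat\sA$, we get $\hat u-\hat\sP h\in\im\hat\sB$.
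\end{proof}

\section{Proofs of the main Theorems \ref{thm:Main} and \ref{thm:Artin}}\label{sec:Proofs}

Write $\cD=\cD_n$ and $\cF=\cF_n$, and regard $\cD$ as a subring of $\cF$. Smooth definable germs are closed under differentiation, composition, division by a coordinate and implicit functions. So $\cD$ is a Henselian local ring, with maximal ideal $(x_1,\dots,x_n)$ and completion $\cF$.

\begin{lemma}[Complete intersections]\label{lem:CI}
If $F_1,\dots,F_r\in\cD$ is a regular sequence in $\cF$, then $(F)\cF\cap\cD=(F)\cD$.
\end{lemma}

\begin{proof}
Let $g\in(F)\cF\cap\cD$. Take $\sA=(F_1,\dots,F_r)$, let $\sP$ be the identity, and let the columns of $\sB$ be the Koszul relations $F_i\mathbf e_j-F_j\mathbf e_i$. Then $\ker\hat\sA=\im\hat\sB$. Theorem \ref{thm:Descent} gives $u$ over $\cD$ with $\hat\sA\hat u=\hat g$. Hence $\sA u=g$, by quasianalyticity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
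Suppose that $\cD$ is not Noetherian. Let $\fp$ be maximal among the ideals that are not finitely generated. By Cohen's argument \cite[Thm.\,3.4]{Mat2}, $\fp$ is prime. Then $\cD/\fp$ is a Noetherian local domain, with completion $\cF/\fp\cF$. By flatness of this completion,
\begin{equation}\label{eq:minimal}
\text{no element of $\cD\setminus\fp$ lies in a minimal prime of $\fp\cF$.}
\end{equation}

\medskip\noindent
\emph{Step I. Generic equations for $\fp$.} Choose $F_1,\dots,F_r\in\fp$, with $r$ maximal, such that an $r\times r$ minor $J$ of their Jacobian matrix is not in $\fp$. We can assume that $J=\p(F)/\p(x_1,\dots,x_r)$. The derivations
\[
\xi_j(f):=\frac{\p(F_1,\dots,F_r,f)}{\p(x_1,\dots,x_r,x_j)},\qquad j>r,
\]
annihilate the $F_i$. They preserve $\fp$, by maximality of $r$. We claim that
\begin{equation}\label{eq:generic}
\fp\cF_\fq=(F)\cF_\fq,\quad\text{for every prime $\fq\supset\fp\cF$ with $J\notin\fq$.}
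\end{equation}

By the Jacobian criterion for formal power series \cite[\S30]{Mat2}, the gradients of a regular system of parameters of $\cF_\fq$ are linearly independent over the residue field. The gradients of the $F_i$ are independent, so we can complete $F$ to a regular system of parameters $(F,y_1,\dots,y_s)$. Then $(\xi_jy_i)$ has rank $s$ over the residue field. So there are $\cF_\fq$-linear combinations $\xi'_i$ of the $\xi_j$ such that $(\xi'_iy_l)$ is the identity matrix. These derivations act on the regular local ring $\cF_\fq/(F)$ and preserve the image of $\fp\cF_\fq$, which is a proper ideal. If this ideal were nonzero, some $\xi_i'$ would lower the order of an element of least order in it. This proves \eqref{eq:generic}.

By \eqref{eq:minimal} and \eqref{eq:generic}, every minimal prime of $\fp\cF$ has height $r$. We can now arrange that $F$ be a regular sequence in $\cF$. Indeed, suppose that $F_1,\dots,F_{i-1}$ is regular, where $i\le r$. The associated primes of $(F_1,\dots,F_{i-1})\cF$ have height $i-1<r$, so there is $f\in\fp^2$ outside all of them. Replace $F_i$ by $F_i+cf$, with $c\in\IR$ generic. This does not change $J$ modulo $\fp$, so the proof of \eqref{eq:generic} applies to the new $F$ and $J$.

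\medskip\noindent
\emph{Step II. A definable denominator.} Let $\mathfrak a$ be the image of $\fp\cF$ in $\cF/(F)$, and let $\mathfrak b$ be its annihilator. By \eqref{eq:generic}, every prime containing $\mathfrak a+\mathfrak b$ contains $J$. So $J^N\in\mathfrak a+\mathfrak b$, for some $N$.

Moreover, $\mathfrak a\cap\mathfrak b=0$. Since $\cF/(F)$ has no embedded primes, it is enough to check this at a minimal prime $\fq$. If $\fq\not\supset\mathfrak a$, then $\mathfrak b_\fq=0$. If $\fq\supset\mathfrak a$, then $\mathfrak a_\fq=0$, by \eqref{eq:minimal} and \eqref{eq:generic}.

Choose finitely many $p_i\in\fp$ which generate $\fp\cF$. Consider the linear system
\[
u+\sum_ip_iy_i=J^N,\qquad p_iu-\sum_jF_jz_{ij}=0\quad\text{for all } i,
\]
in the unknowns $u,y,z$. It has a formal solution, because $J^N\in\mathfrak a+\mathfrak b$. Every formal solution of the homogeneous system has $u\in(F)\cF$, because $\mathfrak a\cap\mathfrak b=0$. We can therefore apply Theorem \ref{thm:Descent}, with $\sP$ the projection to $u$ and $\sB=(F_1,\dots,F_r)$. We get $u\in\cD$ such that $u\equiv J^N\bmod\fp\cF$ and $u\fp\subset(F)\cF$. By \eqref{eq:minimal} and Lemma \ref{lem:CI},
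\[
u\notin\fp\quad\text{and}\quad u\fp\subset(F)\cD.
\]

\medskip\noindent
\emph{Step III. Conclusion.} By maximality of $\fp$, we have $\fp+u\cD=\fp_0+u\cD$, for some finitely generated ideal $\fp_0\subset\fp$. Any $f\in\fp$ can be written $f_0+uf_1$, with $f_0\in\fp_0$. Then $f_1\in\fp$, since $\fp$ is prime. Therefore $\fp=\fp_0+(F)\cD$ is finitely generated, a contradiction.

So $\cD$ is Noetherian. It is regular because its completion is. It is excellent by \cite[Thm.\,102]{Mat1}, which applies to a regular local $\IR$-algebra of dimension $n$, with residue field $\IR$, that has $\IR$-derivations dual to $n$ of its elements.

Finally, let $\sA$ be a matrix over $\cD$, and let the columns of $\sB$ generate its kernel. By flatness, $\ker\hat\sA=\im\hat\sB$. Lemma \ref{lem:strata}, with $\sP=1$ and $g=0$, gives $1=\sB^\s E+D\sA^\s$. Evaluating this identity, we see that $\sB$ generates the formal kernel of $\sA$ at every point near $0$. At each such point, the ring of smooth definable germs is Noetherian, so its completion is faithfully flat. Hence $\sB$ generates the kernel of $\sA$ there. This proves coherence.
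\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Artin}]
Over an excellent Henselian local ring containing $\mathbb Q$, every solution of a polynomial system in the completion can be approximated to any order by solutions in the ring \cite{Pop,Rot}. We reduce to this case by a standard device.

We can assume that $c\geq2$. Put $\bar W:=y-\bar y(x)$. By hypothesis, $\hat G=\bar Z\bar W$, for some matrix $\bar Z$ over $\cF_{n+m}$. The equation $G=ZW$ is polynomial in $(Z,W)$. By Theorem \ref{thm:Main}, it therefore has a solution over $\cD_{n+m}$ with $\hat W\equiv\bar W\bmod(x,y)^c$. The implicit function theorem gives $y(x)\in\cD_n^{\,m}$ such that $y(0)=0$ and $W(x,y(x))=0$. Then $G(x,y(x))=0$, and
\[
\hat y-\bar y=(\bar W-\hat W)(x,\hat y(x))\equiv0\bmod(x)^c.\qedhere
\]
\end{proof}

\end{document}
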